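\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[]{On the dynamical Manin--Mumford problem for\\ products of generic endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the subvarieties of a product of projective spaces of dimension at least two which contain a Zariski dense set of preperiodic points of a product of generic endomorphisms, possibly with repeated factors.
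We prove that they are exactly the preperiodic subvarieties, and we classify them.
\end{abstract}

\maketitle

\section{Introduction}\label{section INTRODUCTION}

Let $X$ be a complex projective variety and let $F\colon X\longrightarrow X$ be a surjective endomorphism.
An irreducible subvariety $Z\subset X$, possibly a point, is \emph{preperiodic} if $F^a(Z)=F^b(Z)$ for some $a\neq b$.
The \emph{dynamical Manin--Mumford problem}, raised by Zhang \cite{Z} for polarized endomorphisms, asks whether a subvariety containing a Zariski dense set of preperiodic points is itself preperiodic.

For multiplication maps of abelian varieties this is Raynaud's theorem \cite{R}.
There are counterexamples coming from complex multiplication, and they led to an amended conjecture (see \cite{GTZ}).

\smallskip
When $X$ is a product of lines and $F$ acts on each factor separately, the picture is well understood.
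Invariant subvarieties have been described in \cite{MS} and \cite{P}, and the Manin--Mumford problem has been solved in \cite{GNY1,GNY2}.
These works rely on tools of one variable, namely the decomposition theory of rational functions and the symmetries of Julia sets.

For projective spaces of higher dimension, there are results on polynomial maps of the plane (see \cite{DFR}) and on generic maps.
An endomorphism of $\PP^n$ is \emph{generic} if it can be defined by forms whose coefficients are algebraically independent over $\QQ$.
Fakhruddin \cite{F2} proved the following.

\begin{theorem}\label{theorem FAKHRUDDIN}
Let $f$ be a generic endomorphism of $\PP^n$ of degree $d\geq 2$.
Then any infinite set of preperiodic points of $f$ is Zariski dense.
\end{theorem}

Here we deal with the case joining these two lines of work, that is products of projective spaces of higher dimension.
As far as we know, it was open already for $f\times f$, with $f$ a generic endomorphism of $\PP^2$.
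Theorem \ref{theorem FAKHRUDDIN} says that each projection of $Z$ is constant or surjective, but it gives no information on the relations between different factors.

\smallskip
Let $X=\PP^{n_1}\times\dots\times\PP^{n_k}$ and $F=f_1\times\dots\times f_k$, where $n_p\geq 2$ and $f_p$ is an endomorphism of degree $d_p\geq 2$.
We call $F$ a \emph{generic product} if the distinct maps among the $f_p$ can be defined by forms whose coefficients, taken all together, are algebraically independent over $\QQ$.
The main example is $f\times\dots\times f$ with $f$ generic.

We say that $Z\subset X$ is \emph{special} if there is a partition of $\{1,\ldots,k\}$ into blocks $I$ such that $Z=\prod_I Z_I$, and each $Z_I\subset \prod_{p\in I}\PP^{n_p}$ is of one of the following types:
\begin{itemize}
\item[--] $I=\{p\}$ and $Z_I$ is a preperiodic point of $f_p$;
\item[--] the maps $f_p$ with $p\in I$ are all equal to one endomorphism $f$ of $\PP^n$, and $Z_I$ is an irreducible $n$-dimensional subvariety on which the maps $f^{a_p}(x_p)$, $p\in I$, coincide for some integers $a_p\geq 0$.
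\end{itemize}
The second type includes the whole factor $\PP^{n_p}$ and the graphs of the iterates.
Our main result is the following.

\begin{theorem}\label{theorem MAIN}
Let $F\colon X\longrightarrow X$ be a generic product and let $Z\subset X$ be an irreducible subvariety.
Then the following are equivalent:
\begin{itemize}
\item[(i)] the preperiodic points of $F$ lying on $Z$ are Zariski dense in $Z$;
\item[(ii)] $Z$ is preperiodic;
\item[(iii)] $Z$ is special.
\end{itemize}
\end{theorem}

Since any number of factors is allowed, the principle of automatic uniformity (cf. \cite{S}) improves Theorem \ref{theorem FAKHRUDDIN} to a uniform statement.
A bound of this kind for the critical curve of a general endomorphism of $\PP^2$ is proved in \cite{GTV}.

\begin{corollary}\label{corollary UNIFORM}
For any $n,d\geq 2$ and $e\geq 1$, there is a constant $B$ with the following property.
If $f$ is a generic endomorphism of $\PP^n$ of degree $d$, then every hypersurface of degree $e$ contains at most $B$ preperiodic points of $f$.
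\end{corollary}

We also determine the rational quotients of these dynamical systems, up to generically finite maps.

\begin{corollary}\label{corollary QUOTIENTS}
Let $F\colon X\longrightarrow X$ be a generic product, and let $\pi\colon X\dashrightarrow Y$ be a dominant rational map such that $\pi\circ F=g\circ\pi$ for some rational self-map $g$ of $Y$.
Then $\pi$ is the projection onto some of the factors of $X$, followed by a generically finite map.
\end{corollary}

Like \cite{F2}, the proof of Theorem \ref{theorem MAIN} combines degeneration and monodromy.
However, we do not compute the Galois action on tuples of preperiodic points.
We let the maps degenerate, so that by equidistribution the Galois orbits accumulate on a product of Cantor sets, whose points are coded by infinite words.
A height estimate provides a limit point whose codes have no common tail, and any equation of $Z$ becomes an identity in the coefficients of the maps, satisfied by this point.
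We then continue the identity along explicit loops of triangular polynomial maps.
The loops move the codes densely, and this forces the equation to be trivial.
Continuing orbits from a degenerate map is the anti-integrable limit of \cite{AA}, and the idea of realizing automorphisms of a shift by loops of polynomials comes from \cite{BDK}, where it is carried out in one variable.

\smallskip
Our argument needs the coefficients to be algebraically independent, so it says nothing about maps defined over number fields.
In the spirit of \cite{DM}, we expect the following stronger statement, which we do not prove.

\begin{conjecture}
Let $n,d\geq 2$ and $k,e\geq 1$.
Then Theorem \ref{theorem MAIN} holds for the subvarieties of $(\PP^n)^k$ of degree at most $e$ and for $F=f\times\dots\times f$, whenever $f$ lies in a suitable non-empty Zariski open subset of the space of endomorphisms of degree $d$.
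\end{conjecture}

The paper is organized as follows.
Section \ref{section PRELIMINARIES} collects what we need about heights and describes the degeneration.
In Section \ref{section MONODROMY} we construct the loops and prove an algebraic independence result for coded points.
Theorem \ref{theorem MAIN} and its corollaries are proved in Section \ref{section PROOF}.

\section{Preliminaries}\label{section PRELIMINARIES}

In this section we recall two known theorems, on density of periodic points and on equidistribution, and we apply the latter to a degenerating endomorphism.

\subsection{Notation}
We write $z=(z^1,\ldots,z^n)$ for the point $[1:z^1:\dots:z^n]\in\PP^n$, and we identify forms of degree $d$ with polynomials of degree at most $d$ in $z$.
Vectors and sequences carry the supremum norm.
The group of $d$-th roots of unity is denoted by $\mu_d$.

Given a finite set $A$, a \emph{code} is a sequence $\omega=(\omega_t)_{t\geq 0}\in A^{\NN}$.
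We endow $A^\NN$ with the product topology, and we denote by $\sigma$ the shift, $(\sigma\omega)_t=\omega_{t+1}$.

\subsection{Periodic points}
The following is a case of \cite[Theorem 5.1]{F1}.

\begin{theorem}\label{theorem DENSITY}
Let $F$ be a surjective endomorphism of a complex projective variety $V$.
If $F^*L\otimes L^{-1}$ is ample for some line bundle $L$, then the periodic points of $F$ are Zariski dense in $V$.
\end{theorem}

In particular, periodic points are dense in any periodic subvariety of a generic product.

\subsection{Heights and equidistribution}
Let $K=\CC(\eps)$.
We fix an extension $|\cdot|$ to $\overline{K}$ of the $\eps$-adic absolute value, with $\log|\eps|=-1$.
Let $h$ be the Weil height on $\PP^n(\overline K)$, normalized by $h([1:\eps])=1$.
By \emph{conjugates} we mean Galois conjugates over $K$.
If $f$ is an endomorphism of degree $d\geq 2$ defined over $K$, then $h\circ f-dh$ is bounded, and hence $h$ is bounded on the preperiodic points of $f$.

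We need the following form of Liouville's inequality.

\begin{lemma}\label{lemma LIOUVILLE}
Let $x\neq y$ be points of $\PP^n(\overline K)$ and let $\ell\geq 1$.
The proportion of the conjugates $(x',y')$ of $(x,y)$ such that $x'$ and $y'$ lie in the affine chart and $|x'-y'|\leq|\eps|^\ell$ is at most $(h(x)+h(y))/\ell$.
\begin{proof}
We may assume that $x$ and $y$ lie in the affine chart.
Choose $j$ such that $\alpha=x^j-y^j\neq 0$.
The average of $\max(0,-\log|\alpha'|)$ over the conjugates $\alpha'$ of $\alpha$ is the contribution of the place $\eps=0$ to $h(1/\alpha)$.
So it is at most $h(1/\alpha)=h(\alpha)\leq h(x)+h(y)$.
\end{proof}
\end{lemma}

Let $\PP^{n,\mathrm{an}}$ be the Berkovich projective space over $\CC((\eps))$, and let $\delta_{\mathrm{Gauss}}$ be the Dirac mass at the Gauss point.
The \emph{canonical measure} $\mu_f$ of $f$ is the weak limit of the probability measures $d^{-nt}(f^t)^*\delta_{\mathrm{Gauss}}$.
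The next result is a special case of the equidistribution theorem over function fields proved in \cite{Fa} and \cite{Gu}, following \cite{Y}.

\begin{theorem}\label{theorem EQUIDISTRIBUTION}
Let $f$ be an endomorphism of $\PP^n$ of degree $d\geq 2$ defined over $K$.
Let $(x_s)$ be a sequence of preperiodic points such that any proper subvariety contains $x_s$ for only finitely many $s$.
Then the uniform probability measures on the conjugates of $x_s$ converge weakly to $\mu_f$ on $\PP^{n,\mathrm{an}}$.
\end{theorem}

\subsection{A degeneration}\label{subsection DEGENERATION}
Let $H_0,\ldots,H_n$ be complex forms of degree $d$ without common zeros in $\PP^n$.
Assume that $H_1,\ldots,H_n$ have a set $A\subset\CC^n$ of $d^n$ simple common zeros.
We consider the endomorphism
\begin{equation}\label{equation DEGENERATION}
f=[\eps H_0:H_1:\dots:H_n]
\end{equation}
over $K$.
For any word $w=(w_0,\ldots,w_{\ell-1})\in A^\ell$, we define the open set
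\begin{equation*}
V_w:=\left\{x\in\PP^{n,\mathrm{an}}\ :\ |f^t(x)-w_t|<1 \textrm{ for } 0\leq t<\ell\right\}.
\end{equation*}
Different words of the same length give disjoint sets.

Let $\mathbb{D}$ be the closed unit polydisc in the affine chart.
For $\zeta\in A$, the equations $H_j(z)=\eps H_0(z)y^j$, with $1\leq j\leq n$, have a solution $z=\theta_\zeta(y)$ given by complex power series in $\eps y$ with constant term $\zeta$.
Hence $\theta_\zeta$ maps $\mathbb{D}$ into $\{|z-\zeta|\leq|\eps|\}$, and it contracts distances by a factor $|\eps|$.
Moreover $f\circ\theta_\zeta$ is the identity, because $H_0(\zeta)\neq 0$.
As $f$ has degree $d^n$ as a map, the $\theta_\zeta$ are all the branches of $f^{-1}$ over $\mathbb{D}$.
So any code $\omega\in A^\NN$ defines a point
\begin{equation}\label{equation FORMAL POINT}
\widehat{x}(\omega):=\lim_{t\to\infty}\theta_{\omega_0}\circ\dots\circ\theta_{\omega_t}(0)\in\CC[[\eps]]^n,
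\end{equation}
which lies in $V_w$ for every initial word $w$ of $\omega$.

\begin{lemma}\label{lemma CYLINDERS}
Let $w$ be a word of length $\ell$. Then
\begin{itemize}
\item[(i)] any two classical points of $V_w$ have distance at most $|\eps|^{\ell-1}$;
\item[(ii)] for any sequence $(x_s)$ as in Theorem \ref{theorem EQUIDISTRIBUTION}, the proportion of the conjugates of $x_s$ lying in $V_w$ tends to $d^{-n\ell}$.
\end{itemize}
\begin{proof}
(i) We have $V_w\subset \theta_{w_0}\circ\dots\circ\theta_{w_{\ell-2}}(\mathbb{D})$.

(ii) The compact set $\theta_{w_0}\circ\dots\circ\theta_{w_{\ell-1}}(\mathbb{D})\subset V_w$ has mass $d^{-n\ell}$ for $d^{-nt}(f^t)^*\delta_{\mathrm{Gauss}}$ as soon as $t\geq\ell$.
Therefore $\mu_f(V_w)\geq d^{-n\ell}$.
Since $V_w$ is open, the lower limit of the proportions is at least $d^{-n\ell}$.
This holds for $d^{n\ell}$ disjoint sets, and the assertion follows.
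\end{proof}
\end{lemma}

\section{Families of orbits and monodromy}\label{section MONODROMY}

In this section we let coded points vary holomorphically with the map, and we study their monodromy.
We deduce that points with unrelated codes are algebraically independent over the coefficients of the maps.
Here absolute values are the usual complex ones.

\smallskip
Fix $n,d\geq 2$, and let $\mathcal{P}$ be the vector space of tuples $G=(G_0,\ldots,G_n)$ of complex forms of degree $d$.
For a bounded sequence $\mathbf{z}=(z_t)_{t\geq 0}$ in $\CC^n$, we consider the equations
\begin{equation}\label{equation ORBIT}
G_j(z_t)-G_0(z_t)\,z_{t+1}^j=0\qquad (t\geq 0,\ 1\leq j\leq n).
\end{equation}
If $G$ defines an endomorphism, they say that $\mathbf{z}$ is an orbit.
Their left-hand sides form a holomorphic map $\Phi\colon\mathcal{P}\times\ell^\infty(\CC^n)\longrightarrow\ell^\infty(\CC^n)$, and we set
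\begin{equation*}
\mathcal{H}:=\left\{(G,\mathbf{z})\ :\ \Phi(G,\mathbf{z})=0 \textrm{ and } D_{\mathbf z}\Phi(G,\mathbf z) \textrm{ is invertible}\right\}.
\end{equation*}
By the implicit function theorem, $\mathcal{H}\longrightarrow\mathcal{P}$ is a local homeomorphism with holomorphic local sections.
So $\mathcal{H}$ is a disjoint union of complex manifolds, on which $z_0$ is a holomorphic function.

Our base point is
\begin{equation*}
G^\circ:=\left(0,\,(z^1)^d-1,\ldots,(z^n)^d-1\right).
\end{equation*}
The fibre of $\mathcal{H}$ over $G^\circ$ is the set of codes $\Sigma:=(\mu_d^n)^\NN$.
We regard $\omega\in\Sigma$ as a tuple of \emph{coordinates} $\omega^1,\ldots,\omega^n\in\mu_d^\NN$.

\begin{lemma}\label{lemma LOCAL}
There is a ball $U\subset\mathcal{P}$ centred at $G^\circ$ over which every $\omega\in\Sigma$ extends to a section of $\mathcal{H}$.
The initial point $x(\omega;G)\in\CC^n$ of this section is continuous in $\omega$.
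If $G\in U$ has algebraically independent coefficients, then $\{x(\omega;G):\omega\in\Sigma\}$ is Zariski dense in $\CC^n$.
\begin{proof}
Let $\Delta\subset\CC^n$ be the closed polydisc of radius $2$, and choose disjoint neighbourhoods $N_\zeta\subset\Delta$ of the points $\zeta\in\mu_d^n$.
When $G=G^\circ$, the system $G_j(z)=G_0(z)y^j$ has the simple solution $z=\zeta$ for all $y\in\Delta$.
So for $G$ in a small ball $U$ it has a holomorphic solution $\theta_\zeta(G,y)\in N_\zeta$ with $\|\partial_y\theta_\zeta\|\leq 1/2$, and the inverse of its Jacobian matrix in $z$ is bounded at these solutions.

By the contraction principle, there is a unique sequence in $\Delta$ such that $z_t=\theta_{\omega_t}(G,z_{t+1})$ for all $t$.
It is holomorphic in $G$, and $z_0$ is continuous in $\omega$.
At this sequence, $D_{\mathbf z}\Phi$ is the product of an invertible block diagonal operator and of an operator at distance at most $1/2$ from the identity.
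Hence we get a section of $\mathcal{H}$.

If $G$ defines an endomorphism, then $z_0$ determines $\omega$, as $z_t\in N_{\omega_t}$.
So periodic codes give infinitely many periodic points, and the last assertion follows from Theorem \ref{theorem FAKHRUDDIN}.
\end{proof}
\end{lemma}

Let $i\neq j$ and let $\varphi\colon\mu_d^\NN\longrightarrow\mu_d$ be a locally constant function.
We define the \emph{move} $M_{i,j,\varphi}\colon\Sigma\longrightarrow\Sigma$ by
\begin{equation}\label{equation MOVE}
\omega^j_t\longmapsto\varphi(\sigma^t\omega^i)\,\omega^j_t\qquad(t\geq 0),
\end{equation}
the other coordinates being unchanged.
Moves are homeomorphisms commuting with $\sigma$.
They all arise from loops in $\mathcal{P}$. Namely,

\begin{proposition}\label{proposition LOOPS}
For any move $M$, there is a loop in $\mathcal{P}$ based at $G^\circ$ which, for every $\omega\in\Sigma$, lifts to a path in $\mathcal{H}$ from $(G^\circ,\omega)$ to $(G^\circ,M\omega)$.
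\begin{proof}
We first solve a scalar equation.
Let $0<\delta\leq 1$, let $|\eta|\leq\delta^2/10$, and let $\rho=(\rho_t)$ be a complex sequence with $\delta\leq|\rho_t|^d\leq\delta^{-1}$.
Then $|\eta\rho_{t+1}\rho_t^{-d}|\leq 1/10$.
So, using the principal branch of the root, the map
\begin{equation*}
(u_t)\longmapsto\left((1+\eta\rho_{t+1}\rho_t^{-d}u_{t+1})^{1/d}\right)
\end{equation*}
is a contraction of the ball $\sup_t|u_t-1|\leq 1/2$.
Let $u$ be its fixed point and set $Y(\rho,\eta):=(\rho_tu_t)$.
This sequence is continuous in $(\rho,\eta)$, it equals $\rho$ when $\eta=0$, and it solves
\begin{equation}\label{equation SCALAR}
y_t^d=\rho_t^d+\eta\, y_{t+1}.
\end{equation}
Moreover $|y_t|^d\geq 17\delta/20$, and hence $|y_t|^{d-1}\geq 17\delta/20>|\eta|$.
Thus the linearization $(\xi_t)\longmapsto(dy_t^{d-1}\xi_t-\eta\xi_{t+1})$ of (\ref{equation SCALAR}) is invertible on $\ell^\infty(\CC)$.

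For $\alpha\in\mu_d^\NN$, let $\chi(\alpha)\in\CC^*$ be the initial term of $y=Y(\alpha,1/10)$, so that $y_t=\chi(\sigma^t\alpha)$.
The function $\chi$ is continuous.
It is also injective, since $y_{t+1}=10(y_t^d-1)$ and $\alpha_t=y_t(1+y_{t+1}/10)^{-1/d}$.
Hence $C:=\{1/\chi(\alpha)\}$ is a Cantor set in $\CC^*$.

Now let $M=M_{i,j,\varphi}$, and write $\varphi=\exp(2\pi\sqrt{-1}\,m/d)$, where $m$ is a locally constant function with integer values.
The level sets of $m$ split $C$ into finitely many disjoint compact sets, and $\CC\smallsetminus C$ is connected.
Therefore there is a loop $\beta\colon[0,1]\longrightarrow\CC\smallsetminus C$ based at $0$, having winding number $m(\alpha)$ around $1/\chi(\alpha)$ for every $\alpha$.
By compactness, we can fix $0<\delta\leq1$ such that
\begin{equation*}
\delta\leq|1-\beta(s)\chi(\alpha)|\leq\delta^{-1}\quad\textrm{for all } s \textrm{ and }\alpha.
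\end{equation*}

Consider the points of $\mathcal{P}$ given, for complex parameters $(c,\lambda,\beta)$, by
\begin{equation*}
G_0=c,\qquad G_j=\lambda\left((z^j)^d-1+\beta z^i\right),\qquad G_l=(z^l)^d-1\quad(l\neq 0,j).
\end{equation*}
Then (\ref{equation ORBIT}) becomes the triangular system
\begin{equation*}
(z^l_t)^d=1+c\,z^l_{t+1}\quad(l\neq j),\qquad (z^j_t)^d=1-\beta z^i_t+\frac{c}{\lambda}\,z^j_{t+1}.
\end{equation*}
So $D_{\mathbf z}\Phi$ is invertible whenever its $n$ diagonal blocks are, and these are, up to a factor $\lambda$, linearizations of equations of type (\ref{equation SCALAR}).

We start from $(c,\lambda,\beta)=(0,1,0)$, which is $G^\circ$.
We increase $c$ to $1/10$, and then $\lambda$ to $\delta^{-2}$.
This path lifts to $\mathcal{H}$ by setting $z^l=Y(\omega^l,c)$ for $l\neq j$ and $z^j=Y(\omega^j,c/\lambda)$.

Next we run along the loop $\beta(s)$.
Let $\rho_t(s)$ be the continuous $d$-th root of $1-\beta(s)\chi(\sigma^t\omega^i)$ such that $\rho_t(0)=\omega^j_t$.
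It is continuous in $s$ uniformly in $t$.
So we get a lift by setting $z^j=Y(\rho(s),\delta^2/10)$ and leaving the other coordinates unchanged.
By the choice of the winding numbers,
\begin{equation*}
\rho_t(1)=\varphi(\sigma^t\omega^i)\,\omega^j_t.
\end{equation*}
Finally, we return to $G^\circ$ along the first path, and the lift ends at $M\omega$.
\end{proof}
\end{proposition}

We say that $\omega_1,\ldots,\omega_k\in\Sigma$ are \emph{unrelated} if
\begin{itemize}
\item[(a)] none of the coordinates $\omega_p^i$ is eventually periodic, and
\item[(b)] $\sigma^a\omega_p\neq\sigma^b\omega_q$ for all $p\neq q$ and all $a,b\geq 0$.
\end{itemize}

\begin{lemma}\label{lemma DENSE ORBIT}
If $\omega_1,\ldots,\omega_k$ are unrelated, then the orbit of $(\omega_1,\ldots,\omega_k)$ under the diagonal action of the group generated by the moves is dense in $\Sigma^k$.
\begin{proof}
We fix $\ell\geq1$ and we show that the first $\ell$ letters of all the $\omega_p$ can be prescribed.
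Choose $\alpha_p\in\mu_d^\NN$ beginning with the letters prescribed for $\omega_p^1$, in such a way that the $k\ell$ sequences $\sigma^t\alpha_p$ with $t<\ell$ are distinct.
Take $L>\ell$ such that they are distinguished by their first $L-\ell$ letters.
Let $\Omega$ be the set of the $kL$ codes $\sigma^t\omega_p$ with $t<L$.

\begin{claim}\label{claim SEPARATION}
There are $\varphi_1,\ldots,\varphi_{n-1}$ such that, after the moves $M_{i,n,\varphi_i}$, the last coordinates of the elements of $\Omega$ are distinct.
\begin{proof}
Fix $N$ with $d^N>|\Omega|^2$, and let $\xi\neq\xi'$ be in $\Omega$.
By (a) and (b), they differ in infinitely many places.
If $\xi^i$ and $\xi'^i$ eventually agree for all $i<n$, then the last coordinates differ in infinitely many places, and they still do after any such moves.

Otherwise there is $i<n$ such that $\sigma^t\xi^i\neq\sigma^t\xi'^i$ for all $t$.
By (a), the sequences $\sigma^t\xi^i$ are distinct.
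So we can choose $t_1,\ldots,t_N$ successively, in such a way that $\sigma^{t_s}\xi^i$ differs from $\sigma^{t_u}\xi^i$ and $\sigma^{t_u}\xi'^i$ for all $u<s$.
We do this for every pair of this kind.
Finitely many sequences are involved, and we take $r$ such that the distinct ones are distinguished by their first $r$ letters.

Now choose the $\varphi_i$ independently and uniformly at random among the functions of the first $r$ letters.
For a pair as above, the $N$ ratios
\begin{equation*}
\varphi_i(\sigma^{t_s}\xi^i)/\varphi_i(\sigma^{t_s}\xi'^i)
\end{equation*}
are independent and uniform in $\mu_d$, because each numerator is a new value of $\varphi_i$.
They are also independent of the other functions.
Hence the new last coordinates of $\xi$ and $\xi'$ coincide with probability at most $d^{-N}$.
Since there are fewer than $d^N$ pairs, some choice separates all of them.
\end{proof}
\end{claim}

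A locally constant function can take arbitrary values at finitely many distinct points.
So, after Claim \ref{claim SEPARATION}, moves of the form $M_{n,j,\varphi}$ allow us to choose freely the first $L$ letters of $\omega^j_p$, for all $p$ and all $j<n$.
We give them the prescribed values, and we make $\omega^1_p$ agree with $\alpha_p$ in its first $L$ letters.
Then the sequences $\sigma^t\omega^1_p$ with $t<\ell$ are distinct.
Thus a last move $M_{1,n,\varphi}$ adjusts the first $\ell$ letters of each $\omega^n_p$.
\end{proof}
\end{lemma}

Let now $F=f_1\times\dots\times f_k$ be a generic product.
We take one copy of $\mathcal{P}$, $G^\circ$, $U$ and $\Sigma$, with the appropriate $n$ and $d$, for each of the distinct maps among the $f_p$.
From now on $\mathcal{P}$, $G^\circ$ and $U$ stand for the products of these copies.
We denote by $\Sigma_p$ the space of codes attached to $f_p$, and $x(\omega_p;G)$ is computed from the component of $G\in U$ attached to $f_p$.
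We call $\omega\in\prod_p\Sigma_p$ \emph{admissible} if, for each of the distinct maps, the codes attached to it are unrelated.

\begin{proposition}\label{proposition INDEPENDENCE}
Let $\omega$ be admissible, and let $P$ be a polynomial on $\mathcal{P}\times\CC^{n_1}\times\dots\times\CC^{n_k}$ such that
\begin{equation}\label{equation IDENTITY}
P\left(G;x(\omega_1;G),\ldots,x(\omega_k;G)\right)=0\quad\textrm{for all }G\in U.
\end{equation}
Then $P=0$.
\begin{proof}
The tuples $(G,\mathbf{z}_1,\ldots,\mathbf{z}_k)$, where each $\mathbf{z}_p$ is a point of $\mathcal{H}$ over the component of $G$ attached to $f_p$, form a space which is locally biholomorphic to $\mathcal{P}$.
Evaluating $P$ at the initial points gives a holomorphic function on this space.
It vanishes near $(G^\circ,\omega)$, and hence on the whole connected component of this point.

By Proposition \ref{proposition LOOPS} and Lemma \ref{lemma DENSE ORBIT}, applied to one factor of $\mathcal{P}$ at a time, this component contains $(G^\circ,\omega')$ for a dense set of $\omega'\in\prod_p\Sigma_p$.
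As $U$ is connected, (\ref{equation IDENTITY}) holds for these $\omega'$, and by continuity it holds for all tuples of codes.
Then Lemma \ref{lemma LOCAL} gives $P(G;\cdot)=0$ for any $G\in U$ with algebraically independent coefficients.
Such points are dense in $U$, so $P=0$.
\end{proof}
\end{proposition}

\section{Proof of Theorem \ref{theorem MAIN}}\label{section PROOF}

The main step is to find one dynamical relation on $Z$. Namely,

\begin{lemma}\label{lemma RELATION}
Let $F$ be a generic product and let $Z\subsetneq X$ be an irreducible subvariety in which preperiodic points are Zariski dense.
Then there exist $(p,a)\neq(q,b)$, with $f_p=f_q$ and $a,b\geq 0$, such that
\begin{equation}\label{equation RELATION}
f_p^a(x_p)=f_q^b(x_q)
\end{equation}
for all $x\in Z$.
\begin{proof}
Suppose that none of the countably many relations (\ref{equation RELATION}) holds on $Z$.
Then there is a sequence of preperiodic points $x_s=(x_{s,1},\ldots,x_{s,k})\in Z$ such that each relation holds for only finitely many $s$.
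Taking $p=q$, we see that each sequence $(x_{s,p})_s$ takes any value finitely many times.
So by Theorem \ref{theorem FAKHRUDDIN} every subsequence of it is Zariski dense in $\PP^{n_p}$.

Let $G^*\in\mathcal{P}$ be a point with algebraically independent coefficients defining our maps, and let $E\subset\CC$ be the algebraic closure of $\QQ(G^*)$.
Preperiodic points are defined over $E$, and hence so is $Z$.
We take a non-zero multihomogeneous polynomial over $E$ vanishing on $Z$, we pass to its norm over $\QQ(G^*)$, and we clear denominators.
We obtain a non-zero polynomial $P(G;x)$ with rational coefficients such that $P(G^*;x_s)=0$ for all $s$.
We use the same letter for its dehomogenization.

Choose $H\in\mathcal{P}$ with algebraically independent coefficients, and let $H(\eps)$ be obtained from it by replacing each component $(H_0,\ldots,H_n)$ with $(\eps H_0,H_1,\ldots,H_n)$.
We may assume that $H(0)\in U$.
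Then each component satisfies the assumptions of Section \ref{subsection DEGENERATION}, and its set $A$ is identified with $\mu_d^n$ through the neighbourhoods $N_\zeta$ in the proof of Lemma \ref{lemma LOCAL}.

The coefficients of $H(\eps)$ are algebraically independent over $\QQ$.
So there is an embedding $E\hookrightarrow\overline{K}$ sending $G^*$ to $H(\eps)$.
We use it to regard the $f_p$ as maps of the form (\ref{equation DEGENERATION}), and the $x_s$ as points over $\overline K$.
Zariski density is unaffected by extension of algebraically closed fields, so Lemma \ref{lemma CYLINDERS} applies to each sequence $(x_{s,p})_s$.
Moreover, $P(H(\eps);\cdot)$ has coefficients in $\CC[\eps]$, and therefore it vanishes at all the conjugates of $x_s$.

Given words $w_1,\ldots,w_k$ of the same length, let $\nu_s(w_1,\ldots,w_k)$ be the proportion of the conjugates of $x_s$ lying in $V_{w_1}\times\dots\times V_{w_k}$.
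After passing to a subsequence, we may assume that all these numbers converge.
By Lemma \ref{lemma CYLINDERS}(ii), the limits sum to $1$ for each length.
Since $V_{w'}\subset V_w$ when $w'$ extends $w$, they are then compatible under extension of words.
Thus they define a probability measure $\nu$ on $\prod_p\Sigma_p$, whose marginal on each $\Sigma_p$ is the uniform product measure.

\begin{claim}\label{claim ADMISSIBLE}
With respect to $\nu$, almost every $\omega$ is admissible.
\begin{proof}
Condition (a) holds almost everywhere because the marginals are uniform.
Let $p\neq q$ with $f_p=f_q=f$, let $a,b\geq0$, and let $h_0$ bound the heights of the preperiodic points of $f$.
For large $s$, the preperiodic points $f^a(x_{s,p})$ and $f^b(x_{s,q})$ are distinct.
By Lemmas \ref{lemma LIOUVILLE} and \ref{lemma CYLINDERS}(i), the proportion of the conjugates for which they lie in a common set $V_w$, with $w$ of length $\ell+1$, is at most $2h_0/\ell$.
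Hence
\begin{equation*}
\nu\left(\sigma^a\omega_p \textrm{ and } \sigma^b\omega_q \textrm{ have the same first } \ell+1 \textrm{ letters}\right)\leq 2h_0/\ell.
\end{equation*}
Letting $\ell\to\infty$, we see that the set where $\sigma^a\omega_p=\sigma^b\omega_q$ has measure zero.
\end{proof}
\end{claim}

\begin{claim}\label{claim IDENTITY}
Any $\omega$ in the support of $\nu$ satisfies (\ref{equation IDENTITY}).
\begin{proof}
Let $w_p$ be the initial word of length $\ell$ of $\omega_p$.
Some conjugate of some $x_s$ lies in $\prod_pV_{w_p}$, and so does $\widehat{x}(\omega):=(\widehat{x}(\omega_1),\ldots,\widehat{x}(\omega_k))$.
Lemma \ref{lemma CYLINDERS}(i) gives $|P(H(\eps);\widehat{x}(\omega))|\leq|\eps|^{\ell-1}$.
As $\ell$ is arbitrary,
\begin{equation}\label{equation FORMAL IDENTITY}
P\left(H(\eps);\widehat{x}(\omega)\right)=0\quad\textrm{in }\CC[[\eps]].
\end{equation}

Let $\Psi(G)$ be the left-hand side of (\ref{equation IDENTITY}), which is holomorphic on $U$.
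For $H'$ in a small ball around $H$ and for small $\eps\in\CC$, we expand
\begin{equation*}
\Psi(H'(\eps))=\sum_{t\geq0}\Psi_t(H')\,\eps^t.
\end{equation*}
The Taylor series of $x(\omega_p;H'(\eps))$ is the series (\ref{equation FORMAL POINT}) attached to $H'$, as both are limits of the same compositions of inverse branches.
Hence $\Psi_t(H)=0$ for all $t$, by (\ref{equation FORMAL IDENTITY}).

Each coefficient of (\ref{equation FORMAL POINT}) is a polynomial over $\QQ$ in the coefficients of $H'$, in the coordinates of the common zeros of $H'_1,\ldots,H'_n$, and in the inverses of the Jacobian determinants at these zeros.
So the holomorphic function $\Psi_t$ is algebraic over the field of rational functions $\QQ(H')$.
If it were not identically zero, its minimal polynomial would have a non-zero constant term.
After clearing denominators, this term would be a non-zero polynomial over $\QQ$ vanishing at $H$, against the choice of $H$.

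Therefore $\Psi(H'(\eps))$ vanishes identically.
For a fixed small $\eps\neq 0$, the points $H'(\eps)$ fill an open subset of $U$, so $\Psi=0$.
\end{proof}
\end{claim}

By Claims \ref{claim ADMISSIBLE} and \ref{claim IDENTITY}, some admissible $\omega$ satisfies (\ref{equation IDENTITY}).
Then Proposition \ref{proposition INDEPENDENCE} gives $P=0$, a contradiction.
\end{proof}
\end{lemma}

The classification now follows by induction on the number of factors.

\begin{proof}[Proof of Theorem \ref{theorem MAIN}]
(iii)$\Rightarrow$(ii)
It suffices to treat a factor $Z_I$ of the second type.
The locus where the maps $f^{a_p}(x_p)$ coincide is finite over $\PP^n$, and the finite map $f\times\dots\times f$ sends it into itself.
So all the forward images of $Z_I$ are among its finitely many irreducible components.

(ii)$\Rightarrow$(i)
Some image $F^a(Z)$ is periodic, and its periodic points are dense by Theorem \ref{theorem DENSITY}.
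Their preimages under the finite surjective map $Z\longrightarrow F^a(Z)$ are preperiodic and dense.

(i)$\Rightarrow$(iii)
We argue by induction on $k$, the empty product being trivial.
As $X$ is special, we may assume $Z\neq X$.
Then a relation (\ref{equation RELATION}) holds on $Z$, and we write $f=f_p=f_q$.
Let $Z'$ be the image of $Z$ under the projection forgetting the $p$-th factor.
It satisfies (i), so $Z'=\prod_JZ'_J$ is special.

If $p=q$, or if $p\neq q$ and $x_q$ is constant on $Z$, then $x_p$ takes finitely many values on $Z$.
Hence $Z$ is the product of $Z'$ and of a preperiodic point.

Otherwise $q$ lies in a block $I$ of the second type, with exponents $a_r$ for $r\in I$.
Let $W\subset\PP^n\times Z'_I$ be defined by (\ref{equation RELATION}), so that $W$ is finite over $Z'_I$.
Since $\dim Z=\dim Z'$, the variety $Z$ is an irreducible component of $W\times\prod_{J\neq I}Z'_J$.
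Therefore $Z=W_0\times\prod_{J\neq I}Z'_J$, where $W_0$ is an $n$-dimensional component of $W$.
On $W_0$, the map $f^{a_q+a}(x_p)$ coincides with all the maps $f^{a_r+b}(x_r)$, $r\in I$.
Thus $Z$ is special.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary UNIFORM}]
Any two generic endomorphisms of $\PP^n$ of degree $d$ differ by an automorphism of the field $\CC$, so we may fix $f$.
Let $k=\binom{n+e}{n}$, and let $D\subsetneq(\PP^n)^k$ be the closed set of the $k$-tuples lying on a hypersurface of degree $e$.
We apply Lemma \ref{lemma RELATION} to each component of the closure of the set of preperiodic points in $D$.
We obtain an integer $\ell$ such that every preperiodic point of $D$ satisfies a relation (\ref{equation RELATION}) with $a,b\leq\ell$.

There is a finite number $B_0$ of points $x\in\PP^n$ such that $f^a(x)=f^b(x)$ for some $a<b\leq\ell$.
Moreover, for any $x$ there are at most $B_1=(\ell+1)^2d^{n\ell}$ points $y$ such that $f^a(x)=f^b(y)$ for some $a,b\leq\ell$.
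If a hypersurface of degree $e$ contained more than $B_0+kB_1$ preperiodic points, we could choose successively $k$ of them satisfying none of these relations.
This is impossible, as they would give a preperiodic point of $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary QUOTIENTS}]
Let $X^\circ\subset X$ be a dense open set on which $\pi$ is a smooth morphism to the smooth locus of $Y$.
Then $X^\circ\times_YX^\circ$ is smooth of dimension $2\dim X-\dim Y$, and a unique component of it contains the diagonal.
Let $\Gamma\subset X\times X$ be the closure of this component.

The image $(F\times F)(\Gamma)$ is irreducible of the same dimension, and it contains the diagonal.
Its general point lies in $X^\circ\times_YX^\circ$, because $\pi\circ F=g\circ\pi$.
So it equals $\Gamma$.
As $F\times F$ is a generic product, $\Gamma$ is special by Theorem \ref{theorem MAIN}.

Since $\Gamma$ contains the diagonal, no block is of the first type, and no block involves two different factors of $X$.
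If a block consists of the two copies of $\PP^{n_p}$, the corresponding subvariety has dimension $n_p$ and contains the diagonal, so it is the diagonal.
Hence $\Gamma=\{(x,y):x_p=y_p\textrm{ for }p\in I\}$ for some $I\subset\{1,\ldots,k\}$.
It follows that $\pi$ factors through the projection onto $\prod_{p\in I}\PP^{n_p}$, and the formula for $\dim\Gamma$ gives $\dim Y=\sum_{p\in I}n_p$.
\end{proof}

\begin{remark}
Let $f$ be a generic endomorphism of $\PP^n$, with $n,d\geq2$, and let $g\colon\PP^n\dashrightarrow\PP^n$ be any dominant rational map sending infinitely many preperiodic points of $f$ to preperiodic points of $f$.
By Theorems \ref{theorem FAKHRUDDIN} and \ref{theorem MAIN}, the graph of $g$ is special for $f\times f$.
Thus $f^a\circ g=f^b$ for some $a,b\geq0$.
Some hypothesis on $f$ is needed here, as one sees by taking a power map for $f$ and a monomial map for $g$.
\end{remark}

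\end{document}
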